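\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,latexsym}
\title{Infinitely Many Embedded Minimal Surfaces in Generic Four-Manifolds with Even Intersection Form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed oriented four-manifold whose intersection form is even and nonzero, such as $S^2\times S^2$, the four-torus or the K3 surface. We show that a generic Riemannian metric on $M$ admits infinitely many connected embedded minimal surfaces, each of least area in its homology class, and that the reciprocals of their areas have divergent sum. Every other closed oriented manifold of dimension at least four has an open set of metrics for which minimizing area in homology modulo torsion produces only finitely many connected surfaces.
\end{abstract}

\section{Introduction}
\label{S:introduction}

Moore \cite{Mo} proved that when a closed four-manifold $M$ carries a generic Riemannian metric, two sheets of a closed minimal surface never cross along planes which are complex for a common orthogonal complex structure. A surgery of Morgan \cite{Mor} saves area at any other transverse crossing, so a cycle of least area in its homology class has no crossings at all. This conclusion, which White \cite{W19} reached by a different route, provides enough embedded minimal surfaces to generate $H_2(M;{\mathbb Z})$. Our goal is to show that when the intersection form is even and nonzero, the same mechanism provides infinitely many.

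Yau \cite{Y} asked whether every closed three-manifold contains infinitely many closed minimal surfaces. For embedded hypersurfaces in ambient dimensions three to seven, this was proved for generic metrics by Irie, Marques and Neves \cite{IMN}, and for all metrics by Song \cite{So}. Much less is known in higher codimension, where min-max methods produce branched immersions; see Pigati and Rivi\`ere \cite{PR} and the recent work of Cheng and Zhou \cite{CZ}. Dimension four presents a special difficulty, because a transverse double point of a surface cannot be removed by a small perturbation. To our knowledge, there was no closed four-manifold on which a generic metric was known to admit infinitely many {\em embedded\/} minimal surfaces.

Let $M$ be a closed connected oriented manifold and set
$$\Lambda = H_2(M;{\mathbb Z})/\hbox{torsion}, \qquad b = \hbox{rank}\,\Lambda .$$
We fix a Euclidean norm $|\cdot |$ on $\Lambda \otimes {\mathbb R}$. For nonzero $w \in \Lambda $, we let $d(w)$ be the largest integer which divides $w$. Given a Riemannian metric $g$ and $\alpha \in \Lambda $, we let
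$$m(\alpha ) = \min \{ \hbox{mass of $T$} : \hbox{$T$ is an integral two-cycle with $[T] = \alpha $ in $\Lambda $} \},$$
the minimum being attained by the compactness theorem of Federer and Fleming \cite{FF}. A cycle $T$ of mass $m([T])$ will be called a {\em minimizer\/}. In particular, it minimizes mass in its integral homology class. By a {\em minimizing surface\/} we mean a minimizer which is a closed connected oriented smoothly embedded surface of multiplicity one. Such a surface is minimal and stable. We write
$${\mathcal C} = \{ w \in \Lambda : \hbox{$w$ is the class of a minimizing surface} \}.$$

A property holds for a {\em generic\/} metric if it holds on a countable intersection of open dense subsets of the space of smooth metrics. We use genericity only through the following result, which rests on the regularity theory of Almgren and Chang \cite{Ch}. It is obtained in the proof of Theorem~2 of \cite{Mo}, and is stated in this form in \cite{W19}.

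\vskip .1in
\noindent
{\bf Embedding Theorem} (Moore, White). {\sl For a generic metric on a closed manifold, the support of every integral two-cycle which minimizes mass in its homology class is a smoothly embedded closed minimal surface.}

\vskip .1in
Our idea is to apply this theorem to {\em sums\/} of minimizers. If two different minimizing surfaces have nonzero intersection number, their union has a crossing, so the sum of their classes is represented by something of smaller area. Thus a supply of minimizing surfaces can serve all homology classes only through combinations which are orthogonal for the intersection form. Counting lattice points shows that a small supply is possible only if the form is diagonal over the integers.

\vskip .1in
\noindent
{\bf Theorem~1.} {\sl Let $M$ be a closed oriented four-manifold with $b \geq 1$, endowed with a generic Riemannian metric.
\begin{enumerate}
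\item[\rm (i)] If $\sum _{w \in {\mathcal C}} d(w)/|w|^2 < \infty $, then there are pairwise disjoint minimizing surfaces $S_1, \ldots , S_b$, each of self-intersection number $\pm 1$, whose classes form a basis of $\Lambda $.
\item[\rm (ii)] If $\sum _{w \in {\mathcal C}} 1/|w| < \infty $, then the conclusion of {\rm (i)} holds, and up to orientation $S_1, \ldots , S_b$ are the only minimizing surfaces.
\end{enumerate}}

\vskip .1in
\noindent
So for a generic metric there are either exactly $b$ minimizing surfaces or a great many. Recall that the intersection form is {\em even\/} if $\alpha \cdot \alpha $ is even for all $\alpha \in \Lambda $, as is the case for every spin four-manifold.

\vskip .1in
\noindent
{\bf Theorem~2.} {\sl Let $M$ be a closed oriented four-manifold whose intersection form is even and nonzero. Then a generic Riemannian metric on $M$ admits infinitely many closed connected embedded minimal surfaces, each of least area in its homology class. More precisely,
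\begin{equation} \sum _{w \in {\mathcal C}} \frac{d(w)}{|w|^2} = \infty . \label{E:diverges}\end{equation}
Consequently, if $N(L)$ is the number of such surfaces of area at most $L$, then $\limsup _{L \rightarrow \infty } N(L)/L^s = \infty $ for every $s < 1$.}

\vskip .1in
\noindent
Theorem~2 follows quickly from Theorem~1. An even form has no class of square $\pm 1$, so (i) gives (\ref{E:diverges}). Since $d(w)$ is at most a constant times $|w|$, the sum of $1/|w|$ over ${\mathcal C}$ diverges as well. A minimizing surface of class $w$ has area $m(w)$, which is comparable to $|w|$ by (\ref{E:norm}) below. Hence the reciprocals of the areas have divergent sum, and this is incompatible with a bound $N(L) = O(L^s)$ for $s < 1$. QED

\vskip .1in
The exponent in (\ref{E:diverges}) cannot be raised in general: when $b = 2$, the sum of $d(w)/|w|^{2+\varepsilon }$ over all nonzero $w \in \Lambda $ converges for each $\varepsilon > 0$.

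Nor can genericity be dropped from the statement about minimizers. Let $g_0$ be a product metric on $S^2 \times S^2$, and let $\omega _1$ and $\omega _2$ be the area forms of the factors. Choose a smooth function $\psi \geq 0$, as small as we like, whose zero set is $(S^2 \times \{q\}) \cup (\{p\} \times S^2)$. For the metric $e^{2\psi }g_0$, the four forms $\pm \omega _1 \pm \omega _2$ have comass one on this set and smaller comass elsewhere. Every minimizer is therefore an integer combination of the two spheres. These spheres cross along simultaneously complex planes, which is exactly the configuration that Moore's theorem excludes.

Finally, the topological hypothesis in Theorem~2 is needed.

\vskip .1in
\noindent
{\bf Theorem~3.} {\sl Let $M$ be a closed oriented manifold which either has dimension at least five, or has dimension four and odd intersection form. Then there is a nonempty open set of metrics on $M$ which have exactly $b$ minimizing surfaces up to orientation.}

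\vskip .1in
\noindent
Thus a closed oriented manifold of dimension at least four has infinitely many minimizing surfaces for generic metrics if and only if it is a four-manifold with even nonzero intersection form. We do not settle whether generic metrics on the remaining four-manifolds, such as $S^4$ or ${\mathbb C}P^2$, admit infinitely many embedded minimal surfaces. Such surfaces would have to be found by other means.

Theorem~1 is related to earlier work on the stable norm of Federer \cite{Fe}. The linear functional used in its proof supports the unit ball of that norm along a face. That minimizers belonging to a common face cannot cross is a familiar principle in codimension one, where it holds for every metric; see Massart \cite{Ma} and Auer and Bangert \cite{AB}. The Embedding Theorem lets us use this principle in codimension two. The proof of Theorem~3 adapts the method of Zhang \cite{Z} for extending calibrations.

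\section{Proof of Theorem~1}
\label{S:proof1}

We fix a metric for which the conclusion of the Embedding Theorem holds, and begin with some elementary properties of $m$. The letter $C$ denotes positive constants which may change from line to line. We have
\begin{equation} m(\alpha + \beta ) \leq m(\alpha ) + m(\beta ), \quad m(-\alpha ) = m(\alpha ), \quad C^{-1}|\alpha | \leq m(\alpha ) \leq C|\alpha |. \label{E:norm}\end{equation}
The lower bound comes from integrating a fixed basis of closed two-forms, and the upper bound from subadditivity. Subadditivity also shows that equality passes to partial sums:
\begin{multline} \hbox{if} \quad m\Big(\sum n_jw_j\Big) = \sum n_j\,m(w_j) \quad \hbox{and} \quad 0 \leq n'_j \leq n_j, \\ \hbox{then} \quad m\Big(\sum n'_jw_j\Big) = \sum n'_j\,m(w_j). \label{E:partial}\end{multline}

By the Embedding Theorem and the constancy theorem, a minimizer $T$ of class $\alpha $ has the form $T = \sum k_j\Sigma _j$. Here the $k_j$ are positive integers and the $\Sigma _j$ are pairwise disjoint closed connected oriented embedded surfaces, which we call the {\em components\/} of $T$. Since
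$$m(\alpha ) = \sum k_j\,\hbox{Area}(\Sigma _j) \geq \sum k_j\,m([\Sigma _j]) \geq m(\alpha ),$$
each component is a minimizing surface. Note that $0 \notin {\mathcal C}$ and ${\mathcal C} = -{\mathcal C}$. If $w = [\Sigma _j]$, disjointness of the components and (\ref{E:norm}) give
\begin{equation} \alpha \cdot w = k_j\,(w \cdot w), \qquad 1 \leq k_j \leq C|\alpha |/|w|. \label{E:hyperplanes}\end{equation}

\vskip .1in
\noindent
{\bf Lemma~1.} {\sl Let $S$ and $S'$ be minimizing surfaces such that
$$m([S] + [S']) = \hbox{\rm Area}(S) + \hbox{\rm Area}(S').$$
Then $S$ and $S'$ are either disjoint or equal as oriented surfaces.}

\vskip .1in
\noindent
Indeed, the mass of the cycle $S + S'$ is at least $m([S]+[S'])$ and at most the sum of the two areas. So $S + S'$ is a minimizer, and no cancellation occurs in it. Its support $S \cup S'$ is then an embedded surface, of which $S$ and $S'$ are connected components. If these components coincide, the absence of cancellation forces the orientations to agree. QED

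\vskip .1in
Our second lemma says that a large minimizing surface is of use to few homology classes. We say that $\alpha $ {\em uses\/} $w \in {\mathcal C}$ if some minimizer of class $\alpha $ has a component of class $w$.

\vskip .1in
\noindent
{\bf Lemma~2.} {\sl There is a constant $C$ such that for all $w \in {\mathcal C}$ and $L \geq 1$, at most $CL^b\,d(w)/|w|^2$ classes $\alpha $ with $|\alpha | \leq L$ use $w$.}

\vskip .1in
\noindent
To see this, write $w = d(w)w_0$ with $w_0$ primitive. By (\ref{E:hyperplanes}) we may assume that $|w| \leq CL$, and the classes in question lie on at most $CL/|w|$ affine hyperplanes of the form $\{ \alpha : \alpha \cdot w_0 = \hbox{constant} \}$. It suffices to show that each such hyperplane contains at most $CL^{b-1}/|w_0|$ lattice points of norm at most $L$, because $|w||w_0| = |w|^2/d(w)$.

This is clear when $b = 1$, so let $b \geq 2$. Since the intersection form is unimodular, $\alpha \mapsto \alpha \cdot w_0$ maps $\Lambda $ onto ${\mathbb Z}$. Its kernel is therefore a lattice of covolume at least $C^{-1}|w_0|$ in the corresponding hyperplane. Suppose that there are $p$ lattice points to be counted on our affine hyperplane. If they span it affinely, their convex hull has a triangulation with these points as vertices and with at least $p - b + 1$ top-dimensional simplices. Each simplex has volume at least $C^{-1}|w_0|$, so $p \leq b - 1 + CL^{b-1}/|w_0|$. If they do not span it, they lie in an affine subspace of dimension at most $b-2$, and $p \leq CL^{b-2}$. As $|w_0| \leq CL$, the desired bound holds in both cases. QED

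\vskip .1in
We say that a set $P \subset \Lambda $ is {\em thick\/} if
$$\liminf _{L \rightarrow \infty } L^{-b}\,\#\{ \alpha \in P : |\alpha | \leq L \} > 0.$$
A thick set is never contained in a finite union of affine hyperplanes. For the rest of the section we assume the hypothesis of (i), which is implied by the hypothesis of (ii). By summing the estimate of Lemma~2 over a tail of the convergent series, we obtain the following:
\begin{equation} \parbox{.85\textwidth}{\sl For each thick set $P$ there is a finite set $F \subset {\mathcal C}$ such that the elements of $P$ which use only classes in $F$ form a thick set.} \label{E:finite}\end{equation}

By a {\em frame\/} we mean a family $S_1, \ldots , S_b$ of minimizing surfaces, whose classes $v_i$ form a basis of $\Lambda \otimes {\mathbb R}$, and whose areas $A_i$ satisfy
\begin{equation} m\Big(\sum n_iv_i\Big) = \sum n_iA_i \quad \hbox{for all integers $n_i \geq 0$.} \label{E:frame}\end{equation}
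By Lemma~1 the surfaces of a frame are pairwise disjoint. The $v_i$ are thus pairwise orthogonal, and $v_i \cdot v_i \neq 0$ since the intersection form is nondegenerate. We will show first that a frame exists, and then that the classes of any frame generate $\Lambda $.

Apply (\ref{E:finite}) with $P = \Lambda $. For each $\alpha $ in the resulting thick set, we choose a minimizer and group its components by class to obtain
$$\alpha = \sum _{w \in F} n_ww, \qquad m(\alpha ) = \sum _{w \in F} n_w\,m(w), \qquad n_w \geq 0.$$
Fix a positive integer $k$. The classes $\alpha $ for which $\{ w \in F : n_w \geq k \}$ fails to span $\Lambda \otimes {\mathbb R}$ lie in finitely many affine hyperplanes, so for some $\alpha $ this set contains a basis. Since $F$ is finite, one basis $v_1, \ldots , v_b$ arises in this way for infinitely many $k$. Now (\ref{E:partial}) shows that any minimizing surfaces in the classes $v_1, \ldots , v_b$ form a frame.

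Given any frame, we let $\ell $ be the linear functional on $\Lambda \otimes {\mathbb R}$ with $\ell (v_i) = A_i$.

\vskip .1in
\noindent
{\bf Lemma~3.} {\sl We have $\ell \leq m$ on $\Lambda $. If $S$ is a minimizing surface such that $\hbox{\rm Area}(S) = \ell ([S])$, then $S$ is one of the oriented surfaces $S_1, \ldots , S_b$.}

\vskip .1in
\noindent
For the first assertion, let $\alpha \in \Lambda $ and choose a positive integer $k$ such that $k\alpha $ is an integer combination of the $v_i$. Let $\gamma = n(v_1 + \cdots + v_b)$, where $n$ is so large that $k\alpha + \gamma $ has nonnegative coefficients. Then (\ref{E:frame}) gives
$$k\ell (\alpha ) + \ell (\gamma ) = m(k\alpha + \gamma ) \leq k\,m(\alpha ) + m(\gamma ) = k\,m(\alpha ) + \ell (\gamma ),$$
so $\ell (\alpha ) \leq m(\alpha )$. If now $S$ is as in the second assertion, then for each $i$
$$\hbox{Area}(S) + A_i = \ell ([S] + v_i) \leq m([S] + v_i) \leq \hbox{Area}(S) + A_i.$$
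By Lemma~1, $S$ is equal to $S_i$ or disjoint from it. It cannot be disjoint from every $S_i$, for then $[S]$ would be orthogonal to a basis and would vanish. QED

\vskip .1in
We will use Lemma~3 twice in the following way. Let $F \subset {\mathcal C}$ be finite and let $K$ be a constant. Suppose that $\alpha $ uses only classes in $F$ and satisfies $m(\alpha ) \leq \ell (\alpha ) + K$. For a minimizer $\sum k_j\Sigma _j$ of class $\alpha $, we have
$$\sum k_j\big( m([\Sigma _j]) - \ell ([\Sigma _j]) \big) = m(\alpha ) - \ell (\alpha ) \leq K.$$
By Lemma~3 the terms in parentheses are nonnegative. Those belonging to components other than $S_1, \ldots , S_b$ are bounded below by a positive number depending only on $F$, so these components have bounded total multiplicity. Hence
\begin{equation} \alpha = \sum _{i=1}^b \mu _iv_i + \beta , \qquad \beta \in B, \label{E:remainder}\end{equation}
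where $\mu _i \geq 0$ is the multiplicity of $S_i$ in the minimizer, and $B \subset \Lambda $ is a finite set which depends only on $F$, $K$ and the frame.

We can now prove (i). Let $\alpha _0 \in \Lambda $ be arbitrary and consider the thick set
$$P = \Big\{ \alpha _0 + \sum n_iv_i : \hbox{the $n_i$ are nonnegative integers} \Big\}.$$
By subadditivity, $m \leq \ell + K$ on $P$, where $K = m(\alpha _0) - \ell (\alpha _0)$. So (\ref{E:finite}) gives a thick subset of $P$ on which (\ref{E:remainder}) holds. The classes for which some $\mu _i$ vanishes lie in finitely many affine hyperplanes. Therefore some $\alpha \in P$ has a minimizer in which all of $S_1, \ldots , S_b$ occur as components. Any further component would be disjoint from all of these and would have class zero, which is impossible. Thus $\alpha $, and with it $\alpha _0$, is an integer combination of the $v_i$.

We have shown that the classes of any frame form an orthogonal basis of the lattice $\Lambda $. Unimodularity then gives $v_i \cdot v_i = \pm 1$, which proves (i).

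For (ii), we assume that $\sum _{w \in {\mathcal C}} 1/|w| < \infty $, and show that reversing the orientation of one surface in a frame yields another frame. We may take this surface to be $S_b$. When $b = 1$ the assertion follows from the symmetry of $m$, so we assume that $b \geq 2$. By (\ref{E:frame}) and Lemma~3, $S_b$ is the only minimizing surface whose class is a positive multiple of $v_b$. By symmetry, $\pm S_b$ are the only minimizing surfaces with class in ${\mathbb Z}v_b$.

Fix $n \geq 1$, and for $L \geq n$ consider the $L^{b-1}$ classes
$$\alpha = n_1v_1 + \cdots + n_{b-1}v_{b-1} - nv_b, \qquad 1 \leq n_i \leq L.$$
They satisfy $m(\alpha ) \leq \ell (\alpha ) + 2nA_b$. If $w \in {\mathcal C}$ is not a multiple of $v_b$, then $v_i \cdot w \neq 0$ for some $i < b$, so $\alpha \cdot w$ takes any given value on at most $L^{b-2}$ of these classes. By (\ref{E:hyperplanes}), at most $CL^{b-1}/|w|$ of them use $w$, with $C$ independent of $w$ and $L$. Hence there is a finite set $F \subset {\mathcal C}$, independent of $L$ and containing $\pm v_b$, such that at least half of these classes use only elements of $F$.

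For such classes (\ref{E:remainder}) holds. If $\mu _i = 0$ for some $i < b$, then $n_i$ is bounded independently of $L$, and this happens for only $O(L^{b-2})$ classes. When $L$ is large we can therefore find an $\alpha $, with $n_i \geq n$ for all $i < b$, which has a minimizer containing all of $S_1, \ldots , S_{b-1}$. The other components have classes orthogonal to $v_1, \ldots , v_{b-1}$, so there is just one of them, namely $S_b$ with one of its orientations. The minimizer is thus
$$n_1S_1 + \cdots + n_{b-1}S_{b-1} + n(-S_b).$$
Since $n$ was arbitrary, (\ref{E:partial}) shows that $S_1, \ldots , S_{b-1}, -S_b$ is a frame.

It follows by repetition that $\pm S_1, \ldots , \pm S_b$ is a frame for every choice of signs. The class of any minimizing surface $S$ is a nonnegative integer combination of the classes of one of these frames. For the functional $\ell $ of that frame we have $\hbox{Area}(S) = \ell ([S])$, and Lemma~3 shows that $S = \pm S_i$ for some $i$. QED

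\section{Proof of Theorem~3}
\label{S:proof3}

There is nothing to prove if $b = 0$. Otherwise, we first find pairwise disjoint closed connected oriented embedded surfaces $S_1, \ldots , S_b$ whose classes form a basis of $\Lambda $. In dimension at least five these exist by general position.

In dimension four, an odd intersection form has an orthogonal basis. This is a theorem of Donaldson \cite{D} when the form is definite, and is part of the classification of unimodular forms \cite[Chapter~II]{MH} when it is indefinite. We represent such a basis by connected embedded surfaces in general position. The points of $S_i \cap S_j$ can then be grouped into pairs of opposite sign. We remove each pair by adding to $S_i$ a thin tube along an arc in $S_j$ which joins the two points and avoids all other intersections. This makes the surfaces disjoint without changing their classes.

Let $U_1, \ldots , U_b$ be disjoint tubular neighborhoods, identified with disc bundles $\pi _i : U_i \rightarrow S_i$ of radius three, and let $\rho $ denote the fiber norm. We give $U_i$ the metric determined by a metric on $S_i$ and an orthogonal connection, and let $g_0$ be a metric on $M$ which agrees with these where $\rho \leq 2$. The pullback $\omega _i$ of the area form of $S_i$ under $\pi _i$ is closed and decomposable, and has length one. Since the classes $[S_i]$ are linearly independent, there are closed two-forms $\Omega _i$ on $M$ such that
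$$\Omega _i = \delta _{ij}\,\omega _j \quad \hbox{on} \quad U_j \cap \{ \rho \leq 2 \}.$$

We set $g = e^{2\psi }g_0$, where $\psi $ is a smooth function with the following properties. It depends only on $\rho $ where $\rho \leq 2$, equals $\rho ^2$ near $S = \bigcup S_i$, and is positive off $S$. Moreover, it is so large outside $\{ \rho < 2 \}$ that all the forms $\sum \pm \Omega _i$ have comass less than one there. These forms then have comass one on $S$ and comass less than one everywhere else. We must show that this situation survives a small change of metric.

The surface $S_i$ is calibrated in $U_i$ for $g_0$, and the conformal factor adds $4\int |V|^2$ to the second variation of area in the direction of a normal field $V$. So $S_i$ is minimal for $g$ and has no nonzero Jacobi fields. By the implicit function theorem, any metric $g'$ sufficiently near $g$ in the smooth topology has an embedded minimal surface $S_i'$ smoothly close to $S_i$. Let $A_i$ and $A_i'$ be the areas of $S_i$ and $S_i'$ in their respective metrics.

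Fix a small $r > 0$. On $U_i \cap \{ \rho \leq r \}$, let $\omega _i'$ be the pullback of the area form of $S_i'$ under the nearest point projection for $g'$. When $g' = g$ this projection is $\pi _i$, since the radial lines in the fibers are normal geodesics, so $\omega _i'$ is smoothly close to $\omega _i$. The function $|\omega _i'|_{g'}$ equals one on $S_i'$. Its normal derivative there is given by the mean curvature and therefore vanishes. It is also $C^2$-close to $|\omega _i|_g = e^{-2\rho ^2}$, whose Hessian is negative definite in the normal directions along $S_i$. Consequently $|\omega _i'|_{g'} < 1$ off $S_i'$, provided that $g'$ is close enough to $g$.

The closed form $\omega _i' - (A_i'/A_i)\omega _i$ is small and has integral zero over $S_i$. On $U_i \cap \{ \rho \leq r \}$ it is therefore equal to $d\eta _i$ for a small one-form $\eta _i$. Let $\chi _i$ be a fixed cutoff function, supported in $U_i \cap \{ \rho < r \}$ and equal to one where $\rho \leq r/2$, and put
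$$\Omega _i' = (A_i'/A_i)\,\Omega _i + d(\chi _i\eta _i).$$
For any signs $\epsilon _i$, the closed form $\Omega ' = \sum \epsilon _i\Omega _i'$ equals $\epsilon _i\omega _i'$ on $U_i \cap \{ \rho \leq r/2 \}$. Elsewhere it is uniformly close to $\sum \epsilon _i\Omega _i$, whose comass is bounded away from one there. Thus for $g'$ near $g$, each $\Omega '$ has comass one on $S' = \bigcup S_i'$ and comass less than one off $S'$.

Finally, let $T$ be an integral cycle of class $\sum x_i[S_i]$, and choose the signs so that $\epsilon _ix_i = |x_i|$. The mass of $T$ for the metric $g'$ is at least
$$T(\Omega ') = \sum |x_i|A_i',$$
and equality is possible only if $T$ is supported in $S'$. By the constancy theorem, $\sum x_iS_i'$ is the only minimizer in its class. The minimizing surfaces for $g'$ are therefore exactly $\pm S_1', \ldots , \pm S_b'$. QED

\begin{thebibliography}{99}

\bibitem{AB} F. Auer and V. Bangert, {\em Differentiability of the stable norm in codimension one\/}, Amer. J. Math. {\bf 128} (2006), 215--238.

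\bibitem{Ch} S. X.-D. Chang, {\em Two-dimensional area minimizing integral currents are classical minimal surfaces\/}, J. Amer. Math. Soc. {\bf 1} (1988), 699--778.

\bibitem{CZ} D. R. Cheng and X. Zhou, {\em Existence of classical minimal surfaces in 4 and 5-manifolds\/}, arXiv:2606.24754.

\bibitem{D} S. K. Donaldson, {\em The orientation of Yang--Mills moduli spaces and 4-manifold topology\/}, J. Differential Geom. {\bf 26} (1987), 397--428.

\bibitem{Fe} H. Federer, {\em Real flat chains, cochains and variational problems\/}, Indiana Univ. Math. J. {\bf 24} (1974), 351--407.

\bibitem{FF} H. Federer and W. H. Fleming, {\em Normal and integral currents\/}, Ann. of Math. {\bf 72} (1960), 458--520.

\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, {\em Density of minimal hypersurfaces for generic metrics\/}, Ann. of Math. {\bf 187} (2018), 963--972.

\bibitem{Ma} D. Massart, {\em Stable norms of surfaces: local structure of the unit ball at rational directions\/}, Geom. Funct. Anal. {\bf 7} (1997), 996--1010.

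\bibitem{MH} J. Milnor and D. Husemoller, {\em Symmetric bilinear forms\/}, Springer, 1973.

\bibitem{Mo} J. D. Moore, {\em Self-intersections of closed parametrized minimal surfaces in generic Riemannian manifolds\/}, arXiv preprint, 2020.

\bibitem{Mor} F. Morgan, {\em On the singular structure of two-dimensional area minimizing surfaces in ${\mathbb R}^n$\/}, Math. Ann. {\bf 261} (1982), 101--110.

\bibitem{PR} A. Pigati and T. Rivi\`ere, {\em A proof of the multiplicity one conjecture for min-max minimal surfaces in arbitrary codimension\/}, Duke Math. J. {\bf 169} (2020), 2005--2044.

\bibitem{So} A. Song, {\em Existence of infinitely many minimal hypersurfaces in closed manifolds\/}, Ann. of Math. {\bf 197} (2023), 859--895.

\bibitem{W19} B. White, {\em Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents\/}, arXiv:1901.05148.

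\bibitem{Y} S.-T. Yau, {\em Problem section\/}, in Seminar on Differential Geometry, Ann. of Math. Studies {\bf 102}, Princeton Univ. Press, 1982, 669--706.

\bibitem{Z} Y. Zhang, {\em On extending calibration pairs\/}, Adv. Math. {\bf 308} (2017), 645--670.

\end{thebibliography}

\end{document}
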